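\documentclass[10pt]{amsart}
\usepackage{a4}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[Complete isomorphisms of $q$-gaussian algebras]{Complete isomorphisms of $q$-gaussian algebras}
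\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $q$-gaussian $C^*$-algebras with infinitely many generators ($-1<q<1$) are pairwise non-isomorphic as operator spaces.
The same holds for the $L_1$ spaces of the $q$-gaussian factors.
Thus the norms of polynomials with matrix coefficients determine $q$, whatever linear change of variables and whatever distortion we allow.
\end{abstract}

\maketitle

\section{Introduction}

The $q$-gaussian variables of Bo\.zejko and Speicher (\cite{BS}) interpolate between fermions, free semicircular variables and classical gaussians.
For $-1<q<1$ let $A_q$ and $\Gamma_q$ be the $C^*$-algebra and the II$_1$ factor generated by a sequence of such variables.
Junge and Lee (\cite{JL}) asked to what extent norm estimates for polynomials can detect $q$.
Following Nou (\cite{N}), they computed the norms of homogeneous polynomials with operator coefficients, and found that for $p\geq 2$ the formula for the $L_p$ norm involves the $q$-symmetrization operator.
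However, this operator is invertible. In each fixed degree the dependence on $q$ can therefore be removed by a linear change of variables, with constants which depend on the degree.
The question remains whether $q$ is an invariant of the operator space itself.

The known results on complete isomorphisms suggest that it is not.
All separable nuclear $C^*$-algebras which are not of type I are completely isomorphic (Kirchberg, \cite{Ki}; see \cite{CS} for injective von Neumann algebras).
The reduced $C^*$-algebras of the non-abelian free groups are completely isomorphic to each other (Arias, \cite{Ar}), and so are the preduals of the free group factors (\cite{HRS}).
Our main result shows that the $q$-gaussian algebras behave in the opposite way.

\begin{thm}\label{main}
Let $-1<q,r<1$. The following are equivalent.
\begin{enumerate}
\item[i)] $A_q$ and $A_r$ are completely isomorphic as operator spaces.
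\item[ii)] $L_1(\Gamma_q)$ and $L_1(\Gamma_r)$ are completely isomorphic as operator spaces.
\item[iii)] $q=r$.
\end{enumerate}
\end{thm}

The corresponding problem for $*$-isomorphisms was settled only recently.
With finitely many generators and $\abs q$ small one obtains the free algebras (Guionnet and Shlyakhtenko, \cite{GS}).
With infinitely many generators, $q=0$ was separated from $q\neq0$ in \cite{BCKW} and \cite{Ca}, and then Ding and Yang (\cite{DY}) proved that $\Gamma_q\cong\Gamma_r$ implies $q=r$.
Their argument uses the multiplication through the $C^*$-algebra generated by $\Gamma_q$ and its commutant.
Theorem \ref{main} contains their theorem in the separable case, and shows that a linear map is enough.
On the linear side, the closest results concern hyperfinite algebras, where the invariant is the flow of weights (\cite{HM, GHZ}).

Theorem \ref{main} follows by symmetry from a one-sided statement. Here $A_r(H)$ and $\Gamma_r(H)$ are the $r$-gaussian algebras of a separable real Hilbert space $H$ of dimension at least $2$.

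\begin{thm}\label{onesided}
Suppose that $A_q$ is completely isomorphic to a completely complemented subspace of $A_r(H)$, or that the same is true for $L_1(\Gamma_q)$ and $L_1(\Gamma_r(H))$.
Then $q=r$ or $\abs q<\abs r$. If $H$ is finite dimensional, then $q=0$.
\end{thm}

The proof has three parts.
First, we prove a rigidity theorem which is not specific to $q$-gaussians.
A completely bounded factorization through a $C^*$-algebra $B$, of arbitrary norm, produces almost multiplicative maps into $M_m(B)$, with control of the $OH$ norms and of the trace of the support.
Second, we consider the operators $\xi\mapsto\sum_ix_i\xi x_i$ for families $(x_i)$ in $M_m(A_r(H))$ of small $OH$ norm.
The Schwarz lemma, applied to an analytic family of representations, bounds their essential norm by $\abs r+o(1)$. This gives $\abs q\leq\abs r$.
Third, we exclude $q=-r$. In this case the model would contain arbitrarily many anticommuting families of Hilbert--Schmidt operators of bounded size.

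Several of the tools have a history.
Lemma \ref{lem-central} uses Popa's averaging argument for intertwiners (\cite{Po}).
The analytic family is a $q$-analogue of the one of Pytlik and Szwarc (\cite{PS}).
The grading by the number of new letters appears in \cite{Av}, and the idea of finding $q$ in the first layer above the compact operators appears in \cite{DY}.

The paper is organized as follows. Section \ref{sec-prelim} contains the preliminaries, section \ref{sec-model} the rigidity theorem, and section \ref{sec-fock} the estimates on the Fock space.
The cases $\abs q>\abs r$ and $q=-r$ are treated in sections \ref{sec-mod} and \ref{sec-sign}.
We use freely the basic theory of operator spaces and von Neumann algebras, including standard forms and the Powers--St\o rmer inequality.

\section{Preliminaries and Notations}\label{sec-prelim}

\subsection{The Fock space realization}
We refer to \cite{BS, BKS, Bo} for the facts in this subsection.
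Subspaces of $H$ are real subspaces, and we use the same letter for their complexifications.
Let $\F(H)$ be the $r$-Fock space, with vacuum $\Omega$.
We write elementary tensors as words $\alpha=e_1\cdots e_n$ and denote the reversed word by $\tilde\alpha$. The reversal is unitary.
For $I\subseteq\{1,\ldots,n\}$ let $\alpha_I$ be the corresponding subword, and let
$$\iota(I)=\#\{(j,i): j<i,\ j\notin I,\ i\in I\}.$$
The concatenation $\mu:H^{\otimes k}\otimes H^{\otimes l}\to H^{\otimes (k+l)}$ satisfies
\begin{equation}\label{mu}
\mu^*\alpha=\sum_{\abs I=k}r^{\iota(I)}\alpha_I\otimes\alpha_{I^c},\qquad \norm\mu^2\leq C_r=\prod_{n\geq1}(1-\abs r^n)^{-1}.
\end{equation}
The same bound holds when one of the two degrees is fixed and the other is arbitrary.

Let $L(\gamma)\xi=\gamma\xi$ and $R(\gamma)\xi=\xi\gamma$ be the creation operators, and let $\Lambda$ be multiplication by $r^n$ on $H^{\otimes n}$.
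For real $e\in H$ we put $s_e=L(e)+L(e)^*$ and $s_e'=R(e)+R(e)^*$. Then
\begin{equation}\label{comm}
[L(e),R(f)]=0,\qquad [L(e)^*,R(f)]=[R(f)^*,L(e)]=\ip ef\Lambda .
\end{equation}
The $s_e$ generate the polynomial algebra $\mathrm{Pol}(H)$, the $C^*$-algebra $A_r(H)$ and the von Neumann algebra $\Gamma_r(H)$.
The vacuum state is a faithful trace, and we identify $L_2(\Gamma_r(H))=\F(H)$. Then $s_e'$ is right multiplication by $s_e$.
The Wick product $W(\xi)$ is defined by $W(\xi)\Omega=\xi$, and
\begin{equation}\label{wick}
W(\xi)W(\eta)\Omega=\sum_\gamma\mu\big(R(\gamma)^*\xi\otimes L(\tilde\gamma)^*\eta\big),
\end{equation}
where $\gamma$ runs over an orthonormal basis of $\F(H)$ consisting of real homogeneous tensors.
For $\xi\in H^{\otimes n}$ we have $\norm{W(\xi)}\leq C_r^{3/2}(n+1)\norm\xi$.
Hence the second quantization $T_s:W(\xi)\mapsto s^nW(\xi)$ maps $\Gamma_r(H)$ into $A_r(H)$ for $0<s<1$.
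We denote by $E_{H'}$ the conditional expectation onto $\Gamma_r(H')$.

\subsection{Notations}
If $N$ has a tracial state $\tau$, then $M_m(N)$ carries the \emph{unnormalized} trace $\Tr$, and $\norm{\cdot}_2$ refers to this trace.
For a finite family $x=(x_i)$ of self-adjoint elements we write
$$\norm x_{OH}=\Big\Vert\sum_ix_i\otimes\overline{x_i}\Big\Vert_{\min}^{1/2},\qquad \Phi_x(\xi)=\sum_ix_i\xi x_i .$$
If $\sum x_i^2\leq1$, then $\Phi_x$ is a self-adjoint contraction on $L_2$.

We call $(A,M)$ a \emph{smooth pair} if $M$ is a von Neumann algebra with a faithful normal tracial state $\tau$, $A$ is a weak* dense unital $C^*$-subalgebra, and there are trace preserving unital completely positive maps $T_s:M\to A$ which converge to the identity as $s\to1$, pointwise in norm on $A$ and pointwise in $\norm\cdot_2$ on $M$.
Thus $(A_r(H),\Gamma_r(H))$ is a smooth pair.
Given smooth pairs $(A,M)$ and $(B,N)$, we say that $A$ \emph{factors through} $B$ if there are completely bounded maps $u:A\to N$ and $v:B\to M$ such that $vT_su(a)\to a$ weak* for all $a\in A$.

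This is the case if $A$ is completely isomorphic to a completely complemented subspace of $B$.
It is also the case under the same assumption on $L_1(M)$ and $L_1(N)$, as we see by restricting the adjoint maps, which are normal.

\section{Building a model}\label{sec-model}

\begin{thm}\label{thm-model}
Let $(A,M)$ and $(B,N)$ be smooth pairs, where $M$ is a $\mathrm{II}_1$ factor, and suppose that $A$ factors through $B$. Then there is a constant $L$ with the following property.
Let $a=(a_1,\ldots,a_d)$ be distinct self-adjoint elements of $M$ with $\sum a_i^2\leq1$, and let $n_0\in\mathbb N$ and $\eps>0$.
Then there are $m\in\mathbb N$, a state $\varphi$ on $M_m(B)$, an element $b_0\in M_m(B)$, and a (nonlinear) map $g\mapsto\hat g$ from the self-adjoint contractions of $M$ to those of $M_m(B)$, such that
\begin{enumerate}
\item[i)] $\abs{\varphi(\hat g_1\cdots\hat g_k)-\tau(g_1\cdots g_k)}\leq\eps$ for all $k\leq n_0$ and all $g_1,\ldots,g_k$, and $\norm{[\varphi,\hat g]}\leq\eps$ for all $g$;
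\item[ii)] the family $x=(\hat a_1,\ldots,\hat a_d)$ satisfies $\sum x_i^2\leq1$ and $\norm x_{OH}\leq L\norm a_{OH}$;
\item[iii)] $\norm{b_0}\leq L$, $\norm{b_0}_2\leq L$ and $\re\varphi(b_0)\geq\frac12$.
\end{enumerate}
\end{thm}

It is important that i) is uniform in $g$, and that $L$ does not depend on $a$, $n_0$ and $\eps$. The proof occupies the rest of this section.

\subsection{Almost unital complete contractions}

\begin{lem}\label{lem-cc}
There are a constant $K\geq1$ and complete contractions $v_n:M_{m_n}(B)\to M$ with $\norm{v_n(1)-1}\leq1/n$ such that the following holds.
For every $n$, every finite dimensional $E\subseteq M$ and every $\eta>0$ there is a linear map $u_n:E\to M_{m_n}(B)$ with
$$\norm{u_n}_{cb}\leq K,\qquad\norm{u_n(a)}_2\leq K\norm a,\qquad\norm{v_nu_n(a)-a}_2\leq\eta\norm a .$$
\end{lem}

\begin{proof}
We have $\sum\norm{u(a_i)}_2^2\leq\norm u_{cb}^2\norm{\sum a_i^*a_i}$.
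By the Hahn--Banach theorem there is a state $\omega$ on $A$ with $\norm{u(a)}_2^2\leq\norm u_{cb}^2\,\omega(a^*a)$.
Let $z\in A^{**}$ be the central projection with $zA^{**}=M$, and let $\omega_0=\omega(z\,\cdot)\in M_*^+$.
Take positive contractions $c\in A$ converging strongly to $z$, and consider the maps $a\mapsto T_{s'}u(T_s(a)c)$ from $M$ to $B$.
Let $s'\to1$, then $c\to z$, then $s\to1$, and pass to convex combinations.
For each finite dimensional $E'\subseteq M$ and $\eta'>0$ we obtain $u':E'\to B$ with $\norm{u'}_{cb}\leq\norm u_{cb}$ and
$$\norm{vu'(a)-a}_2\leq\eta'\norm a,\qquad\norm{u'(a)}_2^2\leq\norm u_{cb}^2\,\omega_0(a^*a)+\eta'\norm a^2 .$$

Choose a nonzero projection $f\in M$ such that $\omega_0\leq2\tau$ on $fMf$, and let $\kappa=\norm{fv(\cdot)f}_{cb}$. Then $\kappa>0$, since $v$ has weak* dense range.
By the Russo--Dye theorem there is a unitary $b\in M_m(B)$ such that $T=[fv(b_{kl})f]$ has norm greater than $\kappa(1-1/n)$.
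Replacing $b$ by a direct sum of copies, we may assume that the spectral projection of $\abs T$ for $(\kappa(1-1/n),\kappa]$ has trace at least $1$.
Choose a row $Y\in M_{1,m}(M)$ such that $YY^*=1$ and $Y^*Y$ lies under this projection.
Put $X=Yw^*$, where $T=w\abs T$ is the polar decomposition.
Then $XX^*=1$, the entries of $X$ and $Y$ lie in $Mf$, and $XTY^*=Y\abs TY^*$. We define
$$v_n(y)=\kappa^{-1}X\,(\mathrm{id}\otimes v)(by)\,Y^*,\qquad u_n(a)=\kappa\,b^*(\mathrm{id}\otimes u')(X^*aY),$$
where $E'$ contains all $X_k^*EY_l$ and $\eta'$ is small.
All the assertions are clear except for the bound on $\norm{u_n(a)}_2$, which follows from
$$\sum_{k,l}\omega_0(Y_l^*a^*X_kX_k^*aY_l)\leq2\sum_l\tau(Y_l^*a^*aY_l)=2\tau(a^*a).\qedhere$$
\end{proof}

\subsection{A homomorphism in the ultraproduct}
Fix a free ultrafilter $\U$ on $\mathbb N$. Let $\bA=\ell_\infty(M)$, $\bB=\prod_nM_{m_n}(B)$ and $\bM=M^\U$.
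We use the same letter for an element of $\bA$ and for its class in the factor $\bM$.
The map $\bv=(v_n):\bB\to\bM$ is a unital complete contraction, so it is completely positive.
Let $\Hi$ be its Stinespring bimodule. It is generated by a unit vector $e$ with
$$\ip{yea}{e}=\tau(\bv(y)a)\qquad(y\in\bB,\ a\in\bM).$$
Let $\Pc$ be the commutant of $\bB$ on $\Hi$. It contains the right action of $\bM$.
We put $\N=B(\ell_2)\bar\otimes\Pc'$, acting on $\ell_2(\Hi)$.

We call a linear map $\psi:\bA\to\N$ \emph{$L$-admissible} if on every finite dimensional $E\subseteq\bA$ it is a point-weak* limit of maps $\psi':E\to M_k(\bB)$, with $k$ arbitrary, such that
$$\norm{\psi'}_{cb}\leq L,\qquad\sup_n\norm{\psi'(a)_n}_2\leq L\norm a .$$
The $L$-admissible maps form a convex, point-weak* compact set.
By Kaplansky's theorem this set is stable under $\psi\mapsto c\,\psi(g\cdot g')\,c'$ for contractions $c,c'\in\N$ and unitaries $g,g'\in\bA$.
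Apply Lemma \ref{lem-cc} in each coordinate and take a cluster point as $E$ increases.
We obtain a $K$-admissible map $\mathbf u:\bA\to\Pc'$ with
\begin{equation}\label{corr}
\ip{\mathbf u(g)e}{eg}=1\qquad\text{for every unitary }g\in\bA .
\end{equation}

For $\xi\in\ell_2(\Hi)$ let $\omega_\xi$ be the vector functional on $\Pc$. Every element of $\Pc_*^+$ has this form.
We call $\xi$ \emph{central} if $\omega_{\xi g}=\omega_\xi$ for all unitaries $g\in\bM$.
In this case let $f\in\N$ be the projection onto $\overline{\Pc\xi}$.
The formula $\pi(a)T\xi=T(\xi a)$, $T\in\Pc$, defines a unital $*$-homomorphism $\pi:\bM\to f\N f$ such that
\begin{equation}\label{pi}
\pi(a)\xi=\xi a .
\end{equation}
The vector $\xi$ is separating for $f\N f$, and by \eqref{pi} the functional $\phi(y)=\ip{y\xi}\xi$ on $\N$ is $\pi(\bM)$-central.

\begin{lem}\label{lem-central}
There are a central unit vector $\xi$, a constant $K_1$ and a $K_1$-admissible map $\psi:\bA\to f\N f$ such that $\re\phi(\psi(g)\pi(g)^*)\geq\frac12$ for all unitaries $g\in\bA$.
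\end{lem}

\begin{proof}
Let $\Hi_0$ be the closed $\bB$-submodule of $\Hi$ generated by the coordinates of all central vectors. It is invariant under $\bM$.
Write $e=e_0+e_1$ with $e_0\in\Hi_0$ and $e_1\perp\Hi_0$.
In the standard form of $\Pc$ consider the closed convex hull of the vectors $\omega_{e_1k}^{1/2}$, for $k$ unitary.
Its element of least norm is invariant, so it equals $\omega_{\xi'}^{1/2}$ for a central vector $\xi'$.
The functional $\omega_{\xi'}$ vanishes on the projection onto $\Hi_0$, and therefore $\xi'=0$.
Hence there is a finitely supported probability measure $\nu$ on the unitaries of $\bA$ with
$$\Big\Vert\int\omega_{e_1k}^{1/2}\,d\nu(k)\Big\Vert\leq\frac1{32K^2}.$$

For $\zeta,\zeta'$ in the unit ball of $\Hi$ and a contraction $y\in\Pc'$ we have
\begin{equation}\label{fid}
\abs{\ip{y\zeta}{\zeta'}}^2\leq2\ip{\omega_\zeta^{1/2}}{\omega_{\zeta'}^{1/2}}.
\end{equation}
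Indeed, let $p\in\Pc$ be the support of $(\omega_\zeta-\omega_{\zeta'})_+$.
The Powers--St\o rmer inequality gives $\omega_\zeta(1-p)+\omega_{\zeta'}(p)\leq\ip{\omega_\zeta^{1/2}}{\omega_{\zeta'}^{1/2}}$, and $\abs{\ip{y\zeta}{\zeta'}}\leq\norm{(1-p)\zeta}+\norm{p\zeta'}$.

We apply \eqref{fid} to $\zeta=e_1g^*$ and $\zeta'=e_1k$, and get $\int\abs{\ip{\mathbf u(kg)e_1}{e_1kg}}\,d\nu(k)\leq\frac14$ for every unitary $g$.
By \eqref{corr},
$$\re\int\ip{\mathbf u(kg)e_0}{e_0kg}\,d\nu(k)\geq\frac34 .$$
A finite direct sum of central vectors is central. So we can approximate $e_0$ by $c\xi$, where $\xi$ is a central unit vector and $c$ is a finite row over $\bB$.
If the approximation is good enough, the last integral is at least $\frac12$ for all $g$ when $e_0$ is replaced by $c\xi$. It remains to put
$$\psi(a)=\int\pi(k)^*c^*\mathbf u(ka)\,cf\,d\nu(k).\qedhere$$
\end{proof}

The next step makes $\psi$ multiplicative. Since the unitary group of $\bM$ has no invariant mean at our disposal, we average over the positions in a long random word.

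\begin{lem}\label{lem-hom}
There are a constant $L$, an $L$-admissible $*$-homomorphism $\pi:\bA\to\N$ and a unit vector $\xi\in\ell_2(\Hi)$ such that $\pi(a)\xi=\xi a$ and $\ip{\xi a}\xi=\tau(a)$ for all $a\in\bA$.
\end{lem}

\begin{proof}
Take $\xi$, $\pi$, $\phi$ and $\psi$ as in Lemma \ref{lem-central}, and write $\norm y_\phi=\norm{y\xi}$.
On $f\N f$ this norm is invariant under left and right multiplication by the unitaries $\pi(g)$.

Fix unitaries $g_1,\ldots,g_p\in\bA$, and let $w=g_{i_1}\cdots g_{i_n}$, where the indices are independent and uniformly distributed.
Let $w_{<l}$ and $w_{>l}$ be the products of the letters before and after position $l$.
Put $h(w)=\psi(w)\pi(w)^*$ and
$$\psi_l(a)=\E\big[\pi(w_{<l})^*\psi(w_{<l}\,a\,w_{>l})\pi(w_{>l})^*\big],\qquad h_l=\E\big[\pi(w_{<l})^*h(w)\pi(w_{<l})\big].$$
Each $\psi_l$ is $K_1$-admissible, and $\re\phi(h_l)\geq\frac12$.
If $d_l$ is the $l$-th difference of the martingale $\E[h(w)\mid i_1,\ldots,i_l]$, then
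$$\psi_l(g_i)\pi(g_i)^*-h_l=\E\big[\pi(w_{<l})^*d_l\,\pi(w_{<l})\mid i_l=i\big].$$
Consequently
$$\sum_{l=1}^n\frac1p\sum_{i=1}^p\norm{\psi_l(g_i)-h_l\pi(g_i)}_\phi^2\leq\sum_{l=1}^n\E\norm{d_l}_\phi^2\leq K_1^2 .$$
We average over $l$, and take a weak* cluster point as $n\to\infty$ and then as the finite set of unitaries increases.
This gives $h\in f\N f$ such that $h\pi$ is $K_1$-admissible and $\re\phi(h)\geq\frac12$.

The set of all $h'\in f\N f$ for which $h'\pi$ is $K_1$-admissible is convex and weak* compact.
It is stable under left multiplication by contractions and under conjugation by the $\pi(g)$. In particular it contains $h^*h/K_1$.
Let $h_0$ be the element of least $\norm\cdot_\phi$-norm in the closed convex hull of the conjugates of $h^*h/K_1$.
Then $h_0$ is positive and commutes with $\pi(\bM)$, and $\phi(h_0)\geq1/(4K_1)$.
Choose $\delta>0$ such that $p_0=1_{[\delta,\infty)}(h_0)\neq0$. Then $p_0\pi$ is a $(K_1/\delta)$-admissible $*$-homomorphism.
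We replace $\pi$ by $p_0\pi$ and $\xi$ by $p_0\xi/\norm{p_0\xi}$. Then \eqref{pi} still holds.
Thus $a\mapsto\ip{\xi a}\xi$ is a tracial state on the II$_1$ factor $\bM$, and it equals $\tau$.
\end{proof}

\subsection{Back to matrices}

\begin{proof}[Proof of Theorem \ref{thm-model}]
Take $L$, $\pi$ and $\xi$ from Lemma \ref{lem-hom}, regard the $a_i$ as constant sequences, and let $\delta>0$ be small.
By convexity we can approximate $\pi$ on $\mathrm{span}\{1,a_1,\ldots,a_d\}$ in the strong* topology by self-adjoint maps $\psi'$ as in the definition of admissibility.
We put $b_0=\psi'(1)$ and $x_i=c\,\psi'(a_i)\,c$, where $c=\max(1,\sum\psi'(a_i)^2)^{-1/2}$.
Note that $c\to1$ strongly, because $\sum\pi(a_i)^2\leq1$.
In this way we find $k$ and $b_0,x_i\in M_k(\bB)$ which satisfy the norm bounds of ii) and iii) in every coordinate, and
$$\norm{x_i\xi-\xi a_i}\leq\delta,\qquad\norm{b_0\xi-\xi}\leq\delta .$$
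After enlarging $k$ we may also choose a unit vector $\xi_0=\sum_jb_jec_j$ with $\norm{\xi-\xi_0}\leq\delta$, where the sum is finite, $b_j\in M_{k,1}(\bB)$ and $c_j\in\bA$.

Let $g\in\bA$ be a self-adjoint contraction.
Kaplansky's theorem, applied to the $k\times k$ corner of $\pi(g)$, gives a self-adjoint contraction $y\in M_k(\bB)$ with $\norm{y\xi_0-\xi_0g}=O(\delta)$, with an absolute constant.
Moreover,
$$\ip{y\xi_0}{\xi_0g}=\sum_{j,j'}\tau\big(\bv(b_{j'}^*yb_j)c_jgc_{j'}^*\big)=\lim_\U\beta_n(y_n,g_n)$$
for uniformly bounded bilinear forms $\beta_n$ on $M_{km_n}(B)\times M$.
For a self-adjoint contraction $g\in M$ let $\sigma_n(g)$ be a self-adjoint contraction $y$ which minimizes $\re(\beta_n(y^2,1)-2\beta_n(y,g))$ up to $1/n$.
For $g=a_i$ we take instead the $n$-th coordinate of $x_i$.
Then for \emph{every} sequence $g=(g_n)$ of self-adjoint contractions, $\sigma(g)=(\sigma_n(g_n))$ satisfies
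$$\norm{\sigma(g)\xi_0-\xi_0g}=O(\delta).$$
It follows that the vector state of $\xi_0$ and the map $\sigma$ satisfy the two estimates of i), with error $O(n_0\delta)$, for all such sequences.

This state is the ultraproduct of the functionals $\beta_n(\cdot,1)$. Their norms and their values at $1$ tend to $1$ along $\U$, so it is also the ultraproduct of states $\varphi_n$.
Since the estimates hold for all sequences, they hold for $\varphi_n$ and $\sigma_n$, uniformly in $g$, for $\U$-almost all $n$.
If $\delta$ is small enough, such an $n$ gives i), ii) and iii) with $m=km_n$.
\end{proof}

\section{Estimates on the Fock space}\label{sec-fock}

Let $H_0\subseteq H$ be finite dimensional, of dimension at least $2$, and let $\F_0=\F(H_0)$.
Letters from $H_0$ are called \emph{old}, and letters from $H_0^\perp$ are called \emph{new}.
We identify $L_2(M_m(\Gamma_r(H)))$ with $S_2^m\otimes\F(H)$, and we often omit the factor $S_2^m$.
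All constants in this section are independent of $m$ and $H_0$.

\subsection{An analytic family of representations}
For $z\in\mathbb C$ and $e\in H_0$ we define operators on $\F_0\otimes\F_0$ by
$$\lambda_z(s_e)=s_e\otimes1+z\Lambda\otimes L(e)^*,\qquad\rho_z(s_e)=1\otimes s_e'+zR(e)^*\otimes\Lambda .$$
We extend $\lambda_z$ to a homomorphism and $\rho_z$ to an antihomomorphism of $M_m(\mathrm{Pol}(H_0))$, letting matrices act on the left and on the right of $S_2^m$, respectively.
The ranges of $\lambda_z$ and $\rho_z$ commute. This follows from \eqref{comm} and from $L(e)^*\Lambda=r\Lambda L(e)^*$, $R(e)^*\Lambda=r\Lambda R(e)^*$.
For a self-adjoint family $x$ in $M_m(\mathrm{Pol}(H_0))$ we put $\Phi_x(z)=\sum_i\lambda_z(x_i)\rho_z(x_i)$.

\begin{lem}\label{lem-schwarz}
For every $\eta>0$ there is $\eps>0$, depending only on $r$ and $\eta$, with the following property.
If $\sum x_i^2\leq1$ and $\norm x_{OH}\leq\eps$, then the spectral radius of $\Phi_x(z)$ is at most $\abs z+\eta$ for all $\abs z\leq\abs r$.
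\end{lem}

\begin{proof}
For $\abs z<1$ we define
\begin{align*}
X(\alpha\otimes\beta)&=\sum_Iz^{\abs I}r^{\iota(I)}\,\alpha\beta_I\otimes\beta_{I^c},\\
Y(\alpha\otimes\beta)&=\sum_I(-z)^{\abs I}r^{\iota(I)+\binom{\abs I}2}\,\alpha\widetilde{\beta_I}\otimes\beta_{I^c}.
\end{align*}
Up to a scalar and a reversal, the part with $\abs I=k$ is $(\mu\otimes1)(1\otimes\mu^*)$.
So $\norm X,\norm Y\leq C_r/(1-\abs z)$ by \eqref{mu}.

In $XY(\alpha\otimes\beta)$ consider the terms in which a given nonempty set of letters of $\beta$ is moved.
The first letter of this set can be moved either by $Y$ or by $X$. The two choices give the same word with opposite coefficients, since $\binom k2+k=\binom{k+1}2$.
Hence $XY=1$. Both operators preserve the total degree, so $Y=X^{-1}$.

Next, $[s_e\otimes1,X](\alpha\otimes\beta)$ consists of the terms in which $L(e)^*$ deletes one of the moved letters.
If this is the $i$-th letter of $\beta$, it contributes the factor $zr^{\abs\alpha+i-1}$.
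Thus $[s_e\otimes1,X]=X(z\Lambda\otimes L(e)^*)$, which means that $\lambda_z=X^{-1}\lambda_0(\cdot)X$.
By symmetry, $\rho_z$ is similar to $\rho_0$ with the same bounds.

Fix $\abs r<R_0<1$ and let $K=C_r^4(1-R_0)^{-4}$.
We have $\Phi_x(z)^k=\sum_w\lambda_z(x_w)\rho_z(x_w^*)$, where $x_w$ runs over the products of length $k$, and $\sum x_wx_w^*=\sum x_w^*x_w\leq1$. Therefore
$$\norm{\Phi_x(z)^k}\leq K\qquad(\abs z\leq R_0,\ k\geq1).$$
Write $\Phi_x(z)=\Phi_x(0)+z\Psi(z)$, where $\Psi$ is a polynomial in $z$, and note that $\norm{\Phi_x(0)}=\norm x_{OH}^2\leq\eps^2$.
On the disc $\abs z\leq R_0$ we get
$$\norm{\Phi_x(z)^k-z^k\Psi(z)^k}\leq\gamma:=(K+\eps^2)^k-K^k .$$
By the maximum principle $\norm{\Psi(z)^k}\leq(K+\gamma)R_0^{-k}$.
So the spectral radius of $\Phi_x(z)$ is at most $\big(\gamma+(K+\gamma)(\abs z/R_0)^k\big)^{1/k}$.
We choose $R_0$ close to $1$, then $k$ large, and then $\eps$ small.
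\end{proof}

Let $\F_{\geq k}$ be the closed span of the words with at least $k$ new letters.
Let $\mathcal S_k\subseteq\F_{\geq k}$ be the closed span of the words with exactly $k$ new letters, all adjacent.
These spaces are bimodules over $\Gamma_r(H_0)$.

\begin{prop}\label{prop-spec}
Let $x$, $\eps$ and $\eta$ be as in Lemma \ref{lem-schwarz}.
\begin{enumerate}
\item[i)] If $H'\supseteq H_0$ is finite dimensional, then the essential norm of $\Phi_x$ on $\F(H')$ is at most $\eps^2$.
\item[ii)] For $k\geq1$ the norm of $\Phi_x$ is at most $\abs r^k+\eta$ on $\F_{\geq k}$, and at most $\abs r^{k+1}+\eta$ on $\F_{\geq k}\ominus\mathcal S_k$.
\end{enumerate}
\end{prop}

\begin{proof}
i) This is the Akemann--Ostrand property, proved as in \cite{Sh}.
By Kuzmin's theorem (\cite{Ku}) the $C^*$-algebra generated by the left creation operators on $\F(H')$ is isomorphic to a Cuntz--Toeplitz algebra, so it is nuclear.
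By \eqref{comm} it commutes modulo compact operators with the $C^*$-algebra of the right creation operators.
Hence the product map into the Calkin algebra is contractive for the minimal tensor norm.

ii) Write a word of $\F_{\geq k}$ as $\alpha u\beta$, where $\alpha$ and $\beta$ are old, and $u$ begins and ends with a new letter.
Let $\mathcal W_n$ be the closed span of these words with $\abs u\leq n$.
The $\mathcal W_n$ are graded bimodules with dense union in $\F_{\geq k}$, and $\mathcal W_{k-1}=0$, $\mathcal W_k=\mathcal S_k$.
Deleting an old letter inside $u$ shortens $u$.
So for $\abs u=n$ the left and right actions of $s_e$ on $\alpha u\beta$ are given, modulo $\mathcal W_{n-1}$, by $\lambda_{r^n}(s_e)$ and $\rho_{r^n}(s_e)$ acting on $\alpha\otimes\beta$.

Let $\xi$ be the projection onto $\mathcal W_n\ominus\mathcal W_{n-1}$ of a finite sum of words.
Then $\xi$ has finite degree, so each functional $\alpha\otimes\beta\mapsto\ip{\alpha u\beta}\xi$ is bounded on $\F_0\otimes\F_0$.
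Therefore $\abs{\ip{\Phi_x^l\xi}\xi}\leq C_\xi\norm{\Phi_x(r^n)^l}$ for all $l$.
Such $\xi$ are dense and $\Phi_x$ is self-adjoint.
By Lemma \ref{lem-schwarz}, the norm of $\Phi_x$ on $\mathcal W_n\ominus\mathcal W_{n-1}$ is at most $\abs r^n+\eta$.
\end{proof}

\subsection{Products across long blocks}
A long block of new letters almost decouples the old letters on its two sides. As a result, products are approximately products of matrices.

Let $\K=\mathbb C^m\otimes\F_0$. We identify $S_2^m\otimes\F_0\otimes\F_0$ with $S_2(\K)$ by sending $\alpha\otimes\beta$, for real words, to the operator $\ip\cdot{\tilde\beta}\alpha$.
Let $G\subseteq H_0^\perp$ be finite dimensional and let $J\geq1$.
Choose an orthonormal basis $(u_a)$ of $G^{\otimes J}$ such that each $W(u_a)$ is self-adjoint.
For $\xi\in L_2(M_m(\Gamma_r(H_0\oplus G)))$ we define the \emph{symbol} $(A_a)$ of $\xi$ in $S_2(\K)$ by
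$$\ip{A_a}{\alpha\otimes\beta}=\ip\xi{\alpha u_a\beta}.$$
If $\xi$ is self-adjoint, then so are the $A_a$.

\begin{lem}\label{lem-symbol}
There is a constant $C$, depending only on $r$, such that the following holds whenever $C\abs r^J\leq1$.
Let $G\perp G'$ be as above. Let $\xi$ and $\xi'$ be elements of $L_4(M_m(\Gamma_r(H_0\oplus G)))$ and $L_4(M_m(\Gamma_r(H_0\oplus G')))$, with symbols $(A_a)$ and $(A_b')$.
Let $P$ be the projection onto the closed span of the words in $\mathcal S_{2J}$ with $J$ letters from $G$ and $J$ letters from $G'$.
Then $\sum_a\norm{A_a}_2^2\leq2\norm\xi_2^2$, and
\begin{align*}
\norm{P(\xi\xi')}_2^2&=\sum_{a,b}\norm{A_aA_b'}_2^2+\theta_1,\\
\ip{P(\xi\xi')}{P(\xi'\xi)}&=r^{J^2}\Big(\sum_{a,b}\ip{A_aA_b'}{A_b'A_a}+\theta_2\Big),
\end{align*}
where $\abs{\theta_1},\abs{\theta_2}\leq C\abs r^J\norm\xi_2^2\norm{\xi'}_2^2$.
\end{lem}

\begin{proof}
Let $\alpha,\beta,\alpha',\beta'$ be old words and let $u,u'$ be new words of length $J$.
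For sets $I$ and $I'$ of positions in $\alpha$ and $\beta$, put $k=\abs{I^c}$, $l=\abs{I'}$ and
$$c(I,I')=r^{\iota(I)+\iota(I')}\,r^{J(k+l)+kl}.$$
Counting inversions, we find
$$\ip{\alpha u\beta}{\alpha'u'\beta'}=\ip u{u'}\sum_{I,I'}c(I,I')\ip{\alpha_I\beta_{I'}}{\alpha'}\ip{\alpha_{I^c}\beta_{I'^c}}{\beta'}.$$
For fixed $(k,l)$ the sum is the form of $r^{J(k+l)+kl}(\mu\otimes\mu)(1\otimes\mathrm{flip}\otimes1)(\mu^*\otimes\mu^*)$, which has norm at most $C_r^2\abs r^{J(k+l)}$.
Hence the map $j:\alpha\otimes\beta\otimes u\mapsto\alpha u\beta$ satisfies
\begin{equation}\label{gram}
j^*j=\Delta_J\otimes1,\qquad\norm{\Delta_J-1}\lesssim\abs r^J,
\end{equation}
where $\Delta_J$ acts on $S_2(\K)$. The symbol of $\xi$ is $j^*\xi$, so the first assertion follows.

Now let $u''$ be a word with $J$ letters from $G$ and $J$ letters from $G'$.
Let $\sum_{a,b}t_{ab}\,u_a\otimes u_b'$ be the component of $\mu^*u''$ in $G^{\otimes J}\otimes G'^{\otimes J}$.
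In the formula \eqref{wick} for $\xi\xi'$ only old $\gamma$ contribute. Using \eqref{mu} we obtain
$$\ip{\xi\xi'}{\alpha u''\beta}=\sum_{a,b}\overline{t_{ab}}\sum_{I,I'}c(I,I')\sum_\gamma\ip\xi{\alpha_Iu_a\beta_{I'}\gamma}\,\ip{\xi'}{\tilde\gamma\alpha_{I^c}u_b'\beta_{I'^c}},$$
where the matrix coefficients are multiplied in the usual way. This holds for polynomials, and in general by density.
Thus, if $j$ now denotes the corresponding map for these words $u''$, then
$$j^*(\xi\xi')=\sum_{a,b}\Theta_{ab}\otimes u_au_b'$$
for some $\Theta_{ab}\in S_2(\K)$. The term $k=l=0$ contributes $A_aA_b'$ to $\Theta_{ab}$.
Every other pair $(k,l)$ involves four maps $\mu$ or $\mu^*$, each with one degree fixed, and one product of Hilbert--Schmidt operators. Summing over $(k,l)$ gives
$$\Big(\sum_{a,b}\norm{\Theta_{ab}-A_aA_b'}_2^2\Big)^{1/2}\lesssim\abs r^J\norm\xi_2\norm{\xi'}_2 .$$
In the same way $j^*(\xi'\xi)=\sum\Theta_{ba}'\otimes u_b'u_a$, with $\Theta_{ba}'$ close to $A_b'A_a$.
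The vectors $u_au_b'$ are orthonormal, and $\ip{u_au_b'}{u_{b'}'u_{a'}}=r^{J^2}\delta_{aa'}\delta_{bb'}$.
Since $P=j(\Delta_{2J}^{-1}\otimes1)j^*$, we get
$$\norm{P(\xi\xi')}_2^2=\sum_{a,b}\ip{\Delta_{2J}^{-1}\Theta_{ab}}{\Theta_{ab}},\qquad
\ip{P(\xi\xi')}{P(\xi'\xi)}=r^{J^2}\sum_{a,b}\ip{\Delta_{2J}^{-1}\Theta_{ab}}{\Theta_{ba}'}.$$
We conclude by \eqref{gram}.
\end{proof}

\section{The case $\abs q>\abs r$}\label{sec-mod}

From now on we assume the hypothesis of Theorem \ref{onesided}. Thus $M=\Gamma_q$, $B=A_r(H)$, $N=\Gamma_r(H)$, and $A_q$ factors through $B$.

\subsection{A normal model}
Let $s_j=s_{e_j}$ be the generators of $\Gamma_q$. For $d\in\mathbb N$ put
$$a_i=\Big\Vert\sum_{j\leq d}s_j^2\Big\Vert^{-1/2}s_i\qquad(1\leq i\leq d).$$
We write $o(1)$ for quantities, or vectors, which tend to $0$ as $d\to\infty$.
The element $\sum_{i\leq d}s_i^2-d=W(\sum_{i\leq d}e_ie_i)$ has norm $O(\sqrt d)$, and $\sum L(e_i)L(e_i)^*\leq C_q$.
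By the Cauchy--Schwarz inequality, the second fact gives $\norm{\sum_{i\leq d}s_i\otimes\overline{s_i}}=O(\sqrt d)$.
If $\xi$ is a tensor of degree $n$ in the letters $e_j$, $j>d$, then $s_iW(\xi)s_i\Omega=q^n\xi+e_i\xi e_i$ for $i\leq d$. Therefore
\begin{equation}\label{source}
\Big\Vert1-\sum a_i^2\Big\Vert=o(1),\qquad\norm a_{OH}=o(1),\qquad\norm{(\Phi_a-q^n)W(\xi)}_2=o(1)\norm\xi .
\end{equation}

We apply Theorem \ref{thm-model} to $a$, with $n_0=d$ and $\eps=e^{-d}$.
After a perturbation of size $O(de^{-d})$ we may assume that the $x_i$ are polynomials.
Since $\norm x_{OH}=o(1)$, Proposition \ref{prop-spec} holds with $\eps,\eta=o(1)$ for every finite dimensional $H_0$ which contains the letters of $x$.
As $\F(H)=\F_0\oplus\F_{\geq1}$, we get
\begin{equation}\label{ess}
\norm{\Phi_x}_{\mathrm{ess}}\leq\abs r+o(1),\qquad\text{and}\qquad\norm{\Phi_x}_{\mathrm{ess}}=o(1)\ \text{ if }\dim H<\infty .
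\end{equation}

The state $\varphi$ is only defined on $M_m(B)$. The gap in \eqref{ess} forces it to be almost normal.

\begin{lem}\label{lem-normal}
We can choose $H_0$ and a positive $D\in L_1(M_m(\Gamma_r(H_0)))$ of trace one such that
$$\norm{\varphi-\Tr(D\,\cdot)}=o(1),\qquad\sum_i\norm{[D^{1/2},x_i]}_2=o(1).$$
\end{lem}

\begin{proof}
A cluster point of the maps $T_s$ is a unital completely positive map from $M_m(N)$ to $M_m(B)^{**}$.
It is the identity on $M_m(B)$, so it is a bimodule map.
Hence $\varphi$ extends to a state $\tilde\varphi$ on $M_m(N)$ with $\norm{[\tilde\varphi,x_i]}=O(de^{-d})$.
By the Hahn--Banach theorem (Day's convexity argument), $\tilde\varphi$ is a weak* limit of normal states $\Tr(D_\alpha\cdot)$ with $\norm{[D_\alpha,x_i]}_1=O(de^{-d})$.

For a self-adjoint contraction $y$ and a density $D$ we have
\begin{equation}\label{PS}
\norm{[D^{1/2},y]}_2\leq2\norm{[D,y]}_1^{1/3}.
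\end{equation}
Indeed, the Powers--St\o rmer inequality for the unitary $e^{ity}$ gives $t\norm{[D^{1/2},y]}_2\leq(t\norm{[D,y]}_1)^{1/2}+t^2$, and we take $t=\norm{[D,y]}_1^{1/3}$.
Thus $\sum_i\norm{[D_\alpha^{1/2},x_i]}_2=o(1)$.
Moreover $\varphi(1-\sum x_i^2)=o(1)$, so eventually $\Phi_xD_\alpha^{1/2}=D_\alpha^{1/2}+o(1)$.

By \eqref{ess}, the vectors $D_\alpha^{1/2}$ are then within $o(1)$ of a finite dimensional spectral subspace of $\Phi_x$ which does not depend on $\alpha$.
After passing to a subnet they are within $o(1)$ of one of them, say $D^{1/2}$. Hence $\norm{\tilde\varphi-\Tr(D\,\cdot)}=o(1)$.
Finally we replace $D^{1/2}$ by the normalization of $E_{H_0}(D^{1/2})$, for $H_0$ large.
\end{proof}

For $j>d$ let $y_j=\norm{s_j}\,\hat g_j$, where $g_j=s_j/\norm{s_j}$.
Let $b$ be a fixed noncommutative polynomial evaluated at some distinct $y_j$'s, and let $b^0$ be the same polynomial evaluated at the $s_j$'s.
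Theorem \ref{thm-model} i), Lemma \ref{lem-normal} and \eqref{PS} give, uniformly in the indices $j$,
\begin{equation}\label{mom}
\Tr(Db)=\tau(b^0)+o(1),\qquad[D^{1/2},b]=o(1),\qquad\Phi_x(bD^{1/2})=\Phi_x(b)D^{1/2}+o(1).
\end{equation}
For fixed $k$, the expansion of $\abs{\Phi_x^k(b)}^2$ has only $d^{2k}$ terms, whereas $\eps=e^{-d}$.
So we can also transfer \eqref{source} to the model:
\begin{equation}\label{eig}
\Phi_x^k(b)D^{1/2}=q^{nk}\,bD^{1/2}+o(1)\qquad\text{if }b^0\text{ is a Wick product of degree }n.
\end{equation}

\subsection{Comparing the essential spectra}
The vectors $\eta_j=y_jD^{1/2}$ satisfy $\ip{\eta_j}{\eta_k}=\delta_{jk}+o(1)$ for all $j,k>d$.
Hence every weak cluster point of the sequence $(\eta_j)$ has norm $o(1)$.
Consequently, for every finite rank projection $Q$,
\begin{equation}\label{escape}
\limsup_{j\to\infty}\norm{Q\eta_j}_2=o(1),
\end{equation}
and the bound does not depend on $Q$.

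\begin{prop}\label{prop-mod}
We have $\abs q\leq\abs r$. If $H$ is finite dimensional, then $q=0$.
\end{prop}

\begin{proof}
By \eqref{mom} and \eqref{eig}, $\Phi_x\eta_j=q\eta_j+o(1)$ for all $j>d$.
Together with \eqref{escape} this gives $\norm{\Phi_x}_{\mathrm{ess}}\geq\abs q-o(1)$. Now compare with \eqref{ess}.
\end{proof}

\begin{rem}{\rm
The same proof shows that $C_\lambda^*(\mathbb F_2\times\mathbb F_2)$ is not completely isomorphic to a completely complemented subspace of $C_\lambda^*(\mathbb F_n)$, for $2\leq n<\infty$.
Both algebras form smooth pairs with their von Neumann algebras by \cite{Ha}, and $\norm{\Phi_x}_{\mathrm{ess}}\leq\norm x_{OH}^2$ in the target by \cite{AO}.
We build $a$ from $d$ free elements of the first copy of $\mathbb F_2$, and take the $s_j$, $j>d$, in the second copy. The eigenvalue $q$ is then replaced by $1$.}
\end{rem}

\section{The case $q=-r$}\label{sec-sign}

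The essential norm does not see the sign of $q$. To recover it we use Theorem \ref{thm-model} iii), which bounds the size of the model, and the following elementary lemma.

\subsection{Anticommuting Hilbert--Schmidt operators}

\begin{lem}\label{lem-anti}
For all $K,t>0$ there are $\delta>0$ and $n\in\mathbb N$ with the following property.
There do not exist $n$ finite families of self-adjoint operators on a Hilbert space such that any two of them, $(A_a)$ and $(A_b')$, satisfy
$$\sum_a\norm{A_a}_2^2\leq K,\qquad\sum_{a,b}\norm{A_aA_b'}_2^2\geq t,\qquad\sum_{a,b}\norm{A_aA_b'+A_b'A_a}_2^2\leq\delta .$$
\end{lem}

\begin{proof}
Suppose that such families exist, with $\delta\leq t$. Then $\sum_{a,b}\Tr(A_aA_b'A_aA_b')\leq-t/2$.
After a real orthogonal change of basis, each family is orthogonal in $S_2$, with decreasing norms.
The map $T\mapsto\sum_aA_aTA_a$ on $S_2$ has Hilbert--Schmidt norm $(\sum_a\norm{A_a}_2^4)^{1/2}$. Thus
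$$\Big\vert\sum_{a,b}\Tr(A_aA_b'A_aA_b')\Big\vert\leq\Big(\sum_a\norm{A_a}_2^4\Big)^{1/2}\Big(\sum_b\norm{A_b'}_2^4\Big)^{1/2},$$
and the same holds for subfamilies.
Since $\sum_{a>p}\norm{A_a}_2^4\leq K^2/p$, there is $p=p(K,t)$ such that the terms with $a>p$ or $b>p$ contribute at most $t/4$.
So $\abs{\Tr(A_aA_b'A_aA_b')}\geq t/(4p^2)$ for some $a,b\leq p$.

We apply this to the first family and each of the others, and use the pigeonhole principle.
We find an operator $T$ in the first family and operators $T_1,\ldots,T_{n'}$ in distinct other families, with $n'\geq(n-1)/p$, such that $V_l=TT_lT$ satisfies $\norm{V_l}_2\geq c=c(K,t)>0$.

The operators $T,T_1,\ldots,T_{n'}$ anticommute up to $\sqrt\delta$ in $S_2$.
For $l\neq l'$, moving $T_{l'}$ once around the trace changes the sign of $\ip{V_l}{V_{l'}}=\Tr(T^2T_lT^2T_{l'})$.
Hence $\ip{V_l}{V_{l'}}=O_K(\sqrt\delta)$, and the $V_l$ are $c$-separated if $\delta$ is small.
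On the other hand, let $e=1_{(\gamma,\infty)}(\abs T)$ with $\gamma=c/(8K)$.
Then $e$ has rank at most $K/\gamma^2$, and $\norm{V_l-eV_le}_2\leq2\gamma K=c/4$.
So the $eV_le$ are $c/2$-separated points in a ball of radius $K^{3/2}$ and of dimension at most $K^2/\gamma^4$.
This bounds $n'$ in terms of $K$ and $t$, and we get a contradiction for $n$ large.
\end{proof}

\subsection{Excluding the opposite sign}

\begin{prop}\label{prop-sign}
If $q\neq0$, then $q\neq-r$.
\end{prop}

\begin{proof}
Suppose that $q=-r\neq0$. By Proposition \ref{prop-mod}, $H$ is infinite dimensional.
We keep the notation of section \ref{sec-mod}, and let $s=1/(8L)$.
Let $\delta$ and $n$ be given by Lemma \ref{lem-anti} for the constants $3/s$ and $s$.
Fix an odd $J\geq3$ such that $\abs r^J$ is small compared with $\delta$ and $s$.
These numbers do not depend on $d$, and $o(1)$ may depend on them.

\emph{Step 1: a weight of bounded size.}
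Define $h\geq0$ by $h^2=\min(D^{1/2},D/s)$, and let $t=\Tr(h^4)$. Then $\Tr(h^2)\leq1/s$ and $t\leq1$.
Split $D$ according to the projection $1_{(s,\infty)}(D^{1/2})$. The lower part has $L_2$ norm at most $s$, and the upper part has trace at most $t$.
By Theorem \ref{thm-model} iii) we get $\frac12-o(1)\leq Lt+Ls$. So for large $d$
\begin{equation}\label{size}
2s\leq t\leq1,\qquad\norm h_2^2\leq1/s .
\end{equation}

Let $k$ be $h$ or $h^2$. Then $k$ is a Lipschitz function of $D^{1/2}$, and $k=D^{1/2}c$ with $c\in M_m(\Gamma_r(H_0))$ and $\norm c^2\leq\max(1,1/s)$.
In particular $\sum_i\norm{[k,x_i]}_2=o(1)$, $[k,y_j]=o(1)$ and $\Phi_xk=k+o(1)$.
Thus $\ip{bk}k=\ip{\Phi_x^l(b)k}k+o(1)$ for each fixed $l$ and each fixed polynomial $b$ in the $y_j$'s.
We expand $b^0$ into Wick products, apply \eqref{eig}, and let $l$ be large. This gives
\begin{equation}\label{momh}
\ip{bk}k=\tau(b^0)\norm k_2^2+o(1)\qquad(k=h,\,h^2).
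\end{equation}

\emph{Step 2: disjoint sets of letters.}
We choose by induction indices $d<j_1<\cdots<j_{nJ}$ and mutually orthogonal finite dimensional subspaces $H_1,\ldots,H_{nJ}$ of $H_0^\perp$.
Suppose that $H'=H_0\oplus\cdots\oplus H_{i-1}$ has been chosen. Recall that $\Phi_x\eta_j=q\eta_j+o(1)$.
Since $\abs q>r^2$, Proposition \ref{prop-spec} ii) shows that the component of $\eta_j$ in $\F_{\geq2}$ is $o(1)$.
Since $q\neq0$, Proposition \ref{prop-spec} i) and \eqref{escape} show that its component in $\F(H')$ is $o(1)$ for all large $j$.
Let $j_i$ be such an index.
Up to $o(1)$, the vector $\eta_{j_i}$ consists of words with exactly one new letter, and this letter is orthogonal to $H'$.
Hence there is a finite dimensional $H_i\perp H'$ such that $Y_i=E_{H_0\oplus H_i}(y_{j_i})$ satisfies
\begin{equation}\label{disj}
Y_iD^{1/2}=y_{j_i}D^{1/2}+o(1),\qquad E_{H_0}(Y_i)D^{1/2}=o(1).
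\end{equation}
As $Y_i$ and $y_{j_i}$ are bounded and self-adjoint, \eqref{mom}, \eqref{eig} and \eqref{momh} remain true for polynomials in the $Y_i$'s.

\emph{Step 3: long blocks.}
Divide $\{1,\ldots,nJ\}$ into $n$ blocks of length $J$.
For a block $\{i_1,\ldots,i_J\}$ let $G=H_{i_1}\oplus\cdots\oplus H_{i_J}$ and
$$Z=\big(2+2q^{J(J-1)/2}\big)^{-1/2}\,(Y_{i_1}\cdots Y_{i_J}+Y_{i_J}\cdots Y_{i_1}).$$
Then $Z$ is self-adjoint, and $Z^0$ is a Wick product of degree $J$ with $\norm{Z^0}_2=1$.
Let $G'$ and $Z'$ correspond to another block.
Then $Z^0Z'^0$ is a Wick product of degree $2J$ with $\norm{Z^0Z'^0}_2=1$, and $\ip{Z^0Z'^0}{Z'^0Z^0}=q^{J^2}=-r^{J^2}$. By \eqref{momh},
\begin{equation}\label{cross}
\norm{ZZ'h^2}_2^2=t+o(1),\qquad\ip{ZZ'h^2}{Z'Zh^2}=-r^{J^2}t+o(1).
\end{equation}

Let $P$ be the projection of Lemma \ref{lem-symbol}. We claim that
\begin{equation}\label{inP}
P(ZZ'h^2)=ZZ'h^2+o(1).
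\end{equation}
Let $i$ belong to one of the two blocks.
Applying $E_{H_i^\perp}$ to $ZZ'D^{1/2}$ replaces $Y_i$ by $E_{H_0}(Y_i)$, so by \eqref{disj} the result is $o(1)$.
Thus, up to $o(1)$, the vector $ZZ'D^{1/2}$ consists of words with at least one letter in each of these $2J$ spaces $H_i$. In particular it is close to $\F_{\geq2J}$.
By \eqref{eig} it is an approximate eigenvector of $\Phi_x$ for the eigenvalue $q^{2J}=r^{2J}$.
By Proposition \ref{prop-spec} ii) its component in $\F_{\geq2J}\ominus\mathcal S_{2J}$ is $o(1)$.
So it is within $o(1)$ of the range of $P$.
This range is a right module over $M_m(\Gamma_r(H_0))$, and \eqref{inP} follows. The same holds for $Z'Zh^2$.

\emph{Step 4: the symbols.}
Let $\xi=\frac12(Zh+hZ)$, and define $\xi'$ in the same way.
By \eqref{size} and \eqref{momh}, $\norm\xi_2^2\leq1/s+o(1)$. Note that the bound $1/s$ does not depend on $J$.
The inequality $\abs{\lambda-\lambda'}\lambda'\leq\abs{\lambda^2-\lambda'^2}$ for $\lambda,\lambda'\geq0$ implies that $\norm{[h,b]h}_2\leq\norm{[h^2,b]}_2$ for every bounded $b$. Hence
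$$\xi\xi'=ZZ'h^2+o(1),\qquad\xi'\xi=Z'Zh^2+o(1).$$
Let $(A_a)$ and $(A_b')$ be the symbols of $\xi$ and $\xi'$. They are self-adjoint.
Lemma \ref{lem-symbol}, \eqref{cross} and \eqref{inP} give $\sum_a\norm{A_a}_2^2\leq2/s+o(1)$ and
$$\sum_{a,b}\norm{A_aA_b'}_2^2=t+O(\abs r^Js^{-2})+o(1),\qquad
\sum_{a,b}\ip{A_aA_b'}{A_b'A_a}=-t+O(\abs r^Js^{-2})+o(1),$$
where the implied constants depend only on $r$.
Therefore $\sum_{a,b}\norm{A_aA_b'+A_b'A_a}_2^2=O(\abs r^Js^{-2})+o(1)$.
By \eqref{size} and the choice of $J$, for large $d$ the symbols of the $n$ blocks contradict Lemma \ref{lem-anti}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{onesided} and \ref{main}]
Theorem \ref{onesided} is the combination of Propositions \ref{prop-mod} and \ref{prop-sign}.
Under condition i) or ii) of Theorem \ref{main} it applies both to $(q,r)$ and to $(r,q)$, so $q=r$. The converse is trivial.
\end{proof}

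\begin{rem}{\rm
Condition ii) of Theorem \ref{main} says that there is a weak* continuous complete isomorphism between $\Gamma_q$ and $\Gamma_r$.
We do not know whether weak* continuity can be omitted.
It is needed here because the $x_i$ must be norm limits of polynomials, and Proposition \ref{prop-spec} i) is not available for general elements of $\Gamma_r$.
The spaces $L_p(\Gamma_q)$ for $1<p<\infty$, and the classification of the algebras with finitely many generators among themselves, are also not covered by our results.}
\end{rem}

\end{document}
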